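\documentclass[journal,onecolumn]{IEEEtran}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb,amsthm}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfB}{\mathbf{B}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\bfh}{\mathbf{h}}
\newcommand{\bfI}{\mathbf{I}}
\newcommand{\bfJ}{\mathbf{J}}
\newcommand{\bfr}{\mathbf{r}}
\newcommand{\bft}{\mathbf{t}}
\newcommand{\bfU}{\mathbf{U}}
\newcommand{\bfw}{\mathbf{w}}
\newcommand{\bfz}{\mathbf{z}}
\newcommand{\bfone}{\mathbf{1}}
\newcommand{\bfdelta}{\boldsymbol{\delta}}
\newcommand{\bfGamma}{\boldsymbol{\Gamma}}
\newcommand{\bfphi}{\boldsymbol{\varphi}}
\newcommand{\bfpsi}{\boldsymbol{\psi}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
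\newcommand{\abs}[1]{|{#1}|}
\newcommand{\set}[1]{\{{#1}\}}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\begin{document}
\title{Polynomially Many Mutually Unbiased Bases\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Orthonormal bases of $\bbC^d$ are mutually unbiased if any two vectors from different bases have an inner product of modulus $d^{-1/2}$.
Such bases are used in quantum state determination and quantum cryptography.
Large families of them are known when $d$ is a prime power or a square, but the classical constructions give only three when $d\equiv2\bmod4$.
We prove that there is an absolute constant $c>0$ such that every $\bbC^d$ has at least $d^c$ mutually unbiased bases.
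This is the analog, asked for by Klappenecker and R\"otteler, of Wilson's power lower bound for orthogonal Latin squares.
The proof shares features with a method for building equiangular tight frames from Hadamard matrices and finite geometries.
\end{abstract}

\section{Introduction}

Mutually unbiased bases are orthonormal bases that lie as far from one another as possible.
Specifically, $k$ orthonormal bases of a $d$-dimensional complex Hilbert space are \textit{mutually unbiased bases} (MUBs) if
\begin{equation}
\label{eq.MUB}
\abs{\ip{\bfphi}{\bfpsi}}^2=\frac1d
\end{equation}
whenever $\bfphi$ and $\bfpsi$ belong to different bases.
For $d\geq2$, let $N(d)$ be the largest such $k$.
One always has $N(d)\leq d+1$, with equality when $d$ is a prime power~\cite{Ivanovic81,WoottersF89}.

For example, three MUBs for $\bbC^4$ are obtained by placing a $2\times2$ Hadamard matrix on each line of the affine plane of order $2$:
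\begin{equation}
\label{eq.example}
\setlength{\arraycolsep}{2pt}
\frac1{\sqrt2}\left[\begin{array}{cccc|cccc|cccc}
+&+&0&0&+&+&0&0&+&+&0&0\\
+&-&0&0&0&0&+&+&0&0&+&+\\
0&0&+&+&+&-&0&0&0&0&+&-\\
0&0&+&-&0&0&+&-&+&-&0&0
\end{array}\right].
\end{equation}

Much less is known in other dimensions; see~\cite{McNultyW26} for a survey.
Tensor products give $N(d)\geq q+1$, where $q$ is the smallest prime power in the factorization of $d$~\cite{KlappeneckerR04}.
For $d\equiv2\bmod4$ this is just $3$, and a recent computer-assisted proof shows $N(6)=3$~\cite{OpenAI26}.
Wocjan and Beth, to whom~\eqref{eq.example} is due, used Latin squares to show $N(s^2)\geq s^{1/14.8}$ for large $s$~\cite{WocjanB05}.
More recently, C\'ardenes Wuttig and Tindall exceeded the tensor product bound in, asymptotically, every eighteenth dimension~\cite{CardenesT26}.
None of these results improves on $3$ uniformly in $d$.

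By contrast, there are at least a fixed power of $n$ mutually orthogonal Latin squares of every large order $n$.
This is a theorem of Chowla, Erd\H{o}s and Straus~\cite{ChowlaES60} that Wilson later sharpened~\cite{Wilson74}.
In 2003, Klappenecker and R\"otteler asked whether $N(d)\rightarrow\infty$, and singled out an analog of Wilson's theorem as being of particular interest~\cite[Section~4]{KlappeneckerR04}.
In this paper we prove such a power bound: there is an absolute constant $c>0$ such that
\begin{equation}
\label{eq.main}
N(d)\geq d^c\quad\text{for all }d\geq2.
\end{equation}
Thus $\log N(d)$ has the same order as $\log d$, however $d$ factors.
Our $c$ is very small, and we make no attempt to compute it.

Our proof shares some features with the hyperoval construction of equiangular tight frames by Fickus, Mixon and Jasper~\cite{FickusMJ16}.
A Steiner frame~\cite{FickusMT12}, like~\eqref{eq.example}, spreads copies of a single Hadamard matrix over a design.
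The insight of~\cite{FickusMJ16} is that an arc splits a plane into parts that can carry Hadamard matrices of two different sizes, and that only the inner products need to be controlled: the space that the vectors span is identified afterwards.
We likewise use arcs to open gaps in a design, use Hadamard matrices of two sizes, and read off the dimension at the end.
The freedom to reach every $d$ comes from the fact that $\abs{\pm a\pm\rmi b}^2=a^2+b^2$ for real $a$ and $b$, whatever the signs.
Several ideas are borrowed.
Gluing Latin squares along the blocks of a design, truncating a geometry and adjoining a point at infinity go back to~\cite{BoseSP60,Wilson74}.
Our small unitary matrices are complex versions of orthogonal designs~\cite{GeramitaS79}.
We pass remainders along a chain as in spectral tetris~\cite{CasazzaFMWZ11}, and we adjoin a few exceptional vectors as in Tremain frames~\cite{FickusJMP18}.

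Section~II sets up the embeddings and lists the known results we use.
In Section~III we construct sparse bases whose inner products have prescribed sizes.
In Section~IV we use them to prove~\eqref{eq.main}, and pose two open problems.

\section{Background}

\subsection{Sparse bases from designs}

Throughout, $K$ is a sufficiently large power of $2$ and $k:=\lfloor K^{1/18}\rfloor$.
The letters $i$ and $j$ denote distinct members of $\set{1,\dotsc,k}$.
We write $\bfone$ and $\bfJ$ for all-ones vectors and matrices, and $\bfdelta_x$ for a standard basis vector.

An \textit{array} on a set $Q$ is a set of $k$-tuples, each consisting of distinct elements of $Q$, such that any two positions display every ordered pair of distinct elements exactly once.
There are at least $n^{1/17}-2$ mutually orthogonal Latin squares of every large order $n$~\cite{Wilson74}.
Any $k-1$ of them give a transversal design with $k$ groups that has a parallel class.
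Relabeling this class as the diagonal and deleting it leaves an array.
So every set of at least $K$ elements carries an array.

\begin{definition}
A \textit{system} on a set $P$ is a sequence of $k$ orthonormal bases of one finite-dimensional Hilbert space, in which every basis vector has a \textit{location} in $P$.
Given $i$ and $j$, the \textit{overlaps at} $(p,p')$ are the nonzero inner products, listed with multiplicity, between vectors of basis $i$ located at $p$ and vectors of basis $j$ located at $p'$.
\end{definition}

Statements about overlaps are meant for all $i\neq j$.
Taking the direct sum of systems concatenates their lists of overlaps.

\begin{definition}
\label{def.embedding}
Let $\bfU$ be a unitary matrix, each entry of which is real or imaginary.
Give each row $a$ a point $x_a\in P$.
Give each column $b$ an $n$-element set $Y_b\subseteq P$, partitioned into \textit{cliques} of size at least $K$.
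For each such clique $Q$ take an array on $Q\cup\set{\infty}$, and regard all the resulting tuples $T$ as an orthonormal basis of a Hilbert space.
For each $i$ and $b$, exactly $n$ tuples from $Y_b$ have $T_i=\infty$; call them $\bfe_{b,1},\dotsc,\bfe_{b,n}$.
Let basis $i$ consist of the tuples with $T_i\neq\infty$, located at $T_i$, and the \textit{row vectors} $\sum_b\bfU(a,b)\bfe_{b,l}$, $1\leq l\leq n$, located at $x_a$.
This system is an \textit{embedding} of $\bfU$.
\end{definition}

By the definition of an array, an embedding has exactly the following overlaps:
\begin{itemize}
\item[(E1)] an overlap $1$ at $(y,y')$, for any distinct $y,y'$ in a common clique;
\item[(E2)] an overlap $\overline{\bfU(a,b)}$ at $(x_a,y)$, whenever $\bfU(a,b)\neq0$ and $y\in Y_b$;
\item[(E3)] an overlap $\bfU(a,b)$ at $(y,x_a)$, for the same $a$, $b$ and $y$.
\end{itemize}
An array on $Q$ itself, without $\infty$, gives a system that has only the overlaps (E1).
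A \textit{fourfold embedding} is a direct sum of four embeddings with the same $\bfU$, $x_a$ and $Y_b$, but possibly different cliques.
The row vectors of the four summands are \textit{tagged} $1$, $2$, $3$ and $4$, respectively.

Our unitary matrices come from the Pauli matrices $\sigma_x,\sigma_y,\sigma_z$.
For $1\leq s\leq n$, let $\bfGamma_s=\sigma_z^{\otimes(s-1)}\otimes\sigma\otimes\bfI_2^{\otimes(n-s)}$, where $\sigma\in\set{\sigma_x,\sigma_y}$ may depend on $s$.
These are anticommuting self-adjoint unitary monomial matrices with disjoint supports, and each is real or imaginary as we please.
Squaring shows that
\begin{equation}
\label{eq.Clifford}
\bfU=\sum_{s=1}^na_s\bfF_s\otimes\bfGamma_s
\end{equation}
is unitary whenever the $\bfF_s$ are commuting real symmetric orthogonal matrices and the $a_s$ are real with $\sum_sa_s^2=1$.

\subsection{Other tools}

A real Hadamard matrix of order $4n^4$ exists for every odd $n$~\cite{MuzychukX06}.
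By Kronecker products, one of order $4gn^4$ exists for every $n\geq1$ and every power $g$ of $2$.

The Hajnal--Szemer\'edi theorem~\cite{HajnalS70} states that a graph of maximum degree less than $r$ has a proper $r$-coloring whose color classes differ in size by at most one.

Finally, if $\abs{f^{(5)}}\asymp\lambda$ on an interval of length $L\geq1$, then the sum of $\rme^{2\pi\rmi f(n)}$ over the integers in that interval is $O(L\lambda^{1/30}+L^{7/8}\lambda^{-1/30})$.
This is van der Corput's estimate~\cite[Theorem~5.13]{Titchmarsh86}.
The Erd\H{o}s--Tur\'an inequality~\cite[Chapter~2]{KuipersN74} states that for any $R\geq1$, the discrepancy of $x_1,\dotsc,x_L$ modulo $1$ is $O(R^{-1}+\sum_{q\leq R}(qL)^{-1}\abs{\sum_n\rme^{2\pi\rmi qx_n}})$.

\section{Sparse bases with prescribed overlaps}

In this section we show that the sizes of the overlaps of a system can be prescribed on a sparse set of positions, subject to one integrality condition.
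For~\eqref{eq.main} it is essential that the cost be polynomial in $K$.
We begin by using arcs to construct designs that avoid a given sparse set of pairs.

\begin{lemma}
\label{lem.cliques}
Fix a positive integer $C$, and let $K$ be large in terms of $C$.
If a graph has $n$ vertices, where $K^{12}\leq n\leq K^C$, and maximum degree at most $n/K^{12}$, then the edges of its complement can be partitioned into cliques of size at least $K$.
\end{lemma}

\begin{proof}
Let $e=\lceil\log n/(3\log K)\rceil$, and take a prime $q$ with $n^{1/e}\leq q\leq2n^{1/e}$.
Then $K^{2.4}\leq q\leq2K^3$.
Inject the vertices at random into the affine space $\bbF_q^e$, which has $O(n^2)$ lines.
The number of vertices on a line is hypergeometric with mean at least $q/2^e$.
By the Chernoff bound, with high probability every line has at least $K^{2.3}$ vertices.
A given $C$-edge matching or star on the points of a line lies in our graph with probability at most $(2K^{-12})^C$.
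There are at most $q^{2C}$ of these per line, and $n^2(2q^2K^{-12})^C\rightarrow0$.
Hence some injection also puts no such matching or star on any line, and so puts fewer than $2C^2$ edges on each line.

It remains to partition the nonedges among the $n'\geq K^{2.3}$ vertices of one line.
Take a prime $p$ with $2\sqrt{n'}\leq p\leq4\sqrt{n'}$.
Place the endpoints of the edges on the arc $\set{(x,x^2)}$ of $\bbF_p^2$, no three points of which are collinear.
Discard all other points of the lines spanned by edges, and place the remaining vertices at random on the remaining points.
Each line spanned by an edge now holds exactly two vertices.
Every other line has $p-O(1)$ available points, each occupied with probability at least $\frac1{17}$.
With high probability all these lines hold at least $p/20\geq K$ vertices, and they are the required cliques.
\end{proof}

The next lemma supplies auxiliary points without overusing any pair.

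\begin{lemma}
\label{lem.greedy}
Let a graph of forbidden pairs on $v\geq K^2$ points have maximum degree at most $v/K^2$.
Consider a list of tasks, each a set of $1$ to $12$ points, with each point in at most $Dv$ tasks, where $Dv\geq1$.
We can add $5K$ points to each task so that, calling a pair in a task \emph{new} if it contains an added point, no new pair is forbidden, no pair is new for more than $\lceil K^4D\rceil$ tasks, and no point lies in more than $22KDv$ tasks.
\end{lemma}

\begin{proof}
Add points one at a time.
There are at most $5KDv^2$ additions, so fewer than $v/4$ points are ever added more than $20KDv$ times, and we stop using such points.
Each point is then in at most $22KDv$ tasks, and in at most $132K^2Dv$ new pairs counted with multiplicity.
It therefore lies in at most $132v/K^2$ pairs that have reached their limit.
So at each stage at most $v/4+6K(1+133v/K^2)<v$ points are unavailable.
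\end{proof}

We call the members of $X\times X$ \textit{cells}, and call ``real'' and ``imaginary'' the two \textit{types}.

\begin{theorem}
\label{thm.completion}
Fix $C$, and let $K$ be large in terms of $C$.
There is a power $g$ of $2$, depending only on $K$, with $K\leq g\leq K^{O(1)}$ for an absolute implied constant, such that the following holds.

Let $\abs X=v$ where $K^{50}\leq v\leq K^C$, and let $1\leq\tau\leq1+K^{-24}$.
Let a symmetric set of cells be \emph{marked} and symmetrically given types, with at most $v/K^{50}$ marked cells in each row and at most $\sqrt v$ on the diagonal.
Let $t:X\times X\rightarrow[0,\tau]$ be symmetric, equal $\tau$ on unmarked cells, and have integer row sums.

Then there is a system on $X\times Z$, where $\abs Z=g$, in which every signed sum of the overlaps at $((x,z),(y,z'))$ has squared modulus $t(x,y)/16$, and has the given type if $(x,y)$ is marked.
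\end{theorem}

\begin{proof}
Let $\varepsilon=\tau-1$ and $h=K^{24}$.
An \textit{item} is a value in $[0,\tau]$ together with a type; items of value $0$ are ignored.
The \textit{complement} of an item of value $\alpha$ has value $\tau-\alpha$ and the other type.
We record a real or imaginary overlap as an item whose value is its squared modulus, with one exception:
in a fourfold embedding, the four overlaps (E2), or (E3), arising from the same $a$, $b$ and $y$ are recorded as one item of value $4\abs{\bfU(a,b)}^2$.

It suffices to build a direct sum of the systems of Section~II in which
\begin{itemize}
\item[($*$)] each pair of locations over $(x,y)$ receives at most one item of each type, these have total value $t(x,y)$, and only the given type occurs if $(x,y)$ is marked,
\end{itemize}
and in which the number of untagged vectors of each basis at each location is divisible by $4$.
Indeed, split each location $p$ into $(p,1),\dotsc,(p,4)$, and move each tagged vector to the location named by its tag.
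Group the untagged vectors in fours, apply a normalized $4\times4$ Hadamard matrix to each group, and put one of the resulting vectors at each $(p,q)$.
An item of value $\alpha$ at $(p,p')$ then contributes exactly one term, of the same type and of squared modulus $\alpha/16$, to the overlaps at each $((p,q),(p',q'))$.
So ($*$) gives the conclusion.

Let $F$ be the field of order $K$, let $F_0$ be an additive subgroup of index $2$ with $1\notin F_0$, and let $\lambda_1,\dotsc,\lambda_k\in F$ be distinct and nonzero.
For any $z,z'\in F$, exactly one of
\begin{equation}
\label{eq.half}
(z,z')=(\zeta+\lambda_i(\xi+1),\ \zeta+\lambda_j\xi),
\qquad
(z,z')=(\zeta+\lambda_i\xi,\ \zeta+\lambda_j(\xi+1))
\end{equation}
has a solution $(\zeta,\xi)\in F\times F_0$.
This is because each has a unique solution in $F\times F$, and the two values of $\xi$ differ by $1$.

\step{Step 1: Marked diagonal cells.}
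Replace $X$ by $X\times F$, lifting $t$, the marks and the types.
We first fill the block $(\set x\times F)^2$ for each originally marked $(x,x)$.

For an item $\alpha$, take a $32\times32$ matrix~\eqref{eq.Clifford} with $\bfF_s=1$ whose five terms represent $\alpha$ and four real items of value $(4-\alpha)/4$.
Distinguish a row and a column that meet in an entry of the first term.
A \textit{device} for $\alpha$ is a fourfold embedding of this matrix with disjoint sets $Y_b$ of size $K^4$.
Repeated use of the Hajnal--Szemer\'edi theorem partitions such a set into cliques of size $K$ in $4K$ ways, no two of which cover a common pair.
Thus up to $K$ devices can share a set without repeating an overlap (E1).
All rows and columns below are placed on previously unused points unless we say otherwise.

For each $(\zeta,\xi)\in F\times F_0$, take a copy of one fixed device for the item required at $(x,x)$.
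In basis $i$, locate its distinguished row at $(x,\zeta+\lambda_i(\xi+1))$, and locate one symbol of its distinguished column at $(x,\zeta+\lambda_i\xi)$.
By~\eqref{eq.half}, every cell of the block receives the required item exactly once.

These devices also put items between $\set x\times F$ and their other points, in positions that depend on $i$.
Let $y_{\zeta,\xi}$ be one of these other points, taken in the same position in every copy.
For $n\in F$, the cell $((x,\zeta+\lambda_i(\xi+n)),y_{\zeta,\xi})$ has received at most one item $\alpha_{y,n}$, which does not depend on $i$, $j$, $\zeta$ or $\xi$.
(It comes from (E2) if $n=1$ and from (E1) or (E3) if $n=0$, and is otherwise zero.)
For each $y,n,\zeta,\xi$, add a device for the complement of $\alpha_{y,n}$, whose distinguished row is located at $(x,\zeta+\lambda_i(\xi+n))$ in basis $i$ and whose distinguished column contains $y_{\zeta,\xi}$.
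The $K$ devices with the same $y,n,\xi$ share all their column points other than $y_{\zeta,\xi}$.

Now every cell between $\set x\times F$ and a point $y_{\zeta,\xi}$ holds two complementary items.
As $\zeta$ varies, the distinguished row runs through $\set x\times F$ in every basis, so all cells between $\set x\times F$ and a given shared point hold the same single item.
Every other cell outside the block holds at most one item.
These last two kinds of items are independent of $i$ and $j$ and are symmetric under transposition.

This uses $O(K^{10})$ points for each $x$.
We can choose them greedily, disjointly for different $x$, so that no cell among them, or between them and $\set x\times F$, is marked.
Subtract the values just supplied from $t$, and mark the affected cells, giving a cell that holds a single item the other type.
By (E1)--(E3), each device contributes an integer to each row sum.
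Writing $X$ and $v$ for the enlarged set and its size, we are left with a problem of the same kind in which each row has at most $v/K^{39}$ marked cells and $t$ vanishes on the marked diagonal cells.

\step{Step 2: Slots, fans and switches.}
Let $A_0$ be the field of order $h/2$, regarded as a subgroup of $A=\bbF_2\times A_0$.
Give each cell $h$ \textit{slots} indexed by $A$.
We will arrange for ($*$) to hold in every slot, using three sources of items that are realized by systems in Step~6.
\begin{itemize}
\item
A \textit{fan} has a root $x$, a set of $K$ to $2K+1$ \textit{leaves} $y$ with offsets $e_y\in A_0$, and a \textit{profile} that assigns an item to each $c\in A$.
It puts the item of $c$ in slot $c+e_y$ of $(x,y)$ for every leaf $y$.
The profile either consists of one real item of value $1$ (a \textit{unit fan}), or has total value $4$, is constant on each of $O(\log K)$ disjoint affine subspaces, and vanishes elsewhere.
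\item
A \textit{switch} has roots $x_0\neq x_1$, leaf sets $Y_b=\set{y_b}\cup L$ for $b=0,1$, where $\abs L=K$ and $y_0\neq y_1$ lie outside $L$, an item $\alpha$, and five distinct slots.
It puts $\alpha$ in the first slot of each cell in $\set{x_b}\times Y_{1-b}$, and a real item of value $(4-\alpha)/4$ in the other four slots of each cell in $\set{x_b}\times Y_b$.
Modulo $1$, its effect on the cell totals is
\begin{equation}
\label{eq.switch}
\alpha\,[(x_0,y_1)-(x_1,y_1)+(x_1,y_0)-(x_0,y_0)].
\end{equation}
\item
Each unmarked cell will have a set $H(x,y)=H(y,x)$ of \textit{reserved} slots.
Each of its other slots receives a real \textit{background} item of value $1$.
\end{itemize}

Let $\ell=K^6$, and use binary digits to regard $\calT=\set{0,\dotsc,8K-1}\times\set{0,\dotsc,\ell-1}\times\set{0,\dotsc,15}$ as a vector space over $\bbF_2$.
Its first coordinate is the \textit{region}.
A \textit{layout} is an affine injection $\iota:\calT\rightarrow A$ whose linear part maps the region coordinate into $A_0$.
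Each unmarked cell will have a layout, and its reserved set will be $\iota(\calT)$.
Fix a layout $\iota_0$ whose image avoids $A_0$, and call the $\ell$ slots $\iota_0(0,s,2)$ \textit{standard ports}.
For any other $c\in A$, some layout agrees with $\iota_0$ at every $(0,s,2)$ and maps $(0,0,8)$ to $c$.
Indeed, these conditions define an affine injection on a subspace of region $0$, and $A_0$ is large enough to extend it.

\step{Step 3: The other marked cells.}
Make one task $\set{x,y}$ for each slot $c$ of each marked cell $(x,y)$ with $x\neq y$.
Apply Lemma~\ref{lem.greedy} with $D=2K^{-15}$, forbidding marked pairs, so that no pair is new twice.
From $x$ and the added points, form disjoint sets $S_1\ni x$ and $S_2$ of size $2K$.
The cells of $S_1\times S_2$ and $S_2\times S_1$ are \textit{service cells}.
Give them all one layout that agrees with $\iota_0$ at every $(0,s,2)$, and for which $c$ is either a standard port or the image of $(0,0,8)$.
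Add a switch with $x_0=x$, $x_1\in S_1$, $y_1=y$ and $\set{y_0}\cup L\subseteq S_2$.
Its item is the one required at $(x,y)$, its first slot is $c$, and its other slots are standard ports.
Every slot of every marked cell now satisfies ($*$).

Give all other unmarked cells the layout $\iota_0$, and call them \textit{plain}.
Each row has at most $v/K^{12}$ cells that are not plain.
Any two distinct points in a leaf set chosen so far form a plain cell, and this will remain true of all later leaf sets.

\step{Step 4: Correcting the totals modulo $1$.}
Let $R(x,y)\in\bbR/\bbZ$ be $h\,t(x,y)$ minus the total value that switches have put in $(x,y)$.
It vanishes on marked cells.
Its row and column sums vanish, by~\eqref{eq.switch} and the hypothesis on $t$.
Identifying $X$ with $\set{1,\dotsc,v}$, it follows that
\begin{equation*}
R=\sum_{a,b<v}\biggl(\sum_{x\leq a}\sum_{y\leq b}R(x,y)\biggr)[(a,b)-(a+1,b)+(a+1,b+1)-(a,b+1)].
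\end{equation*}
For each marked cell $(x,y)$, use Lemma~\ref{lem.greedy} to choose $x',y'$, and substitute the combination of unmarked cells $(x,y')-(x',y')+(x',y)$ for $(x,y)$ throughout.
The left-hand side is unchanged.
Each bracket becomes a closed walk $\sum_{s\in\bbZ_r}[(x_s,y_s)-(x_{s+1},y_s)]$ on unmarked cells, with $r\leq6$.
Each cell lies on $O(1)$ of these walks, and each point on $O(v)$ of them.

Apply Lemma~\ref{lem.greedy} to the walks with $D=O(1)$, forbidding pairs that are not plain, to give each walk a further point $w$ and a $K$-element set $L$.
The walk equals
\begin{equation*}
\sum_{s\in\bbZ_r}[(x_s,y_s)-(x_{s+1},y_s)+(x_{s+1},w)-(x_s,w)].
\end{equation*}
By~\eqref{eq.switch}, any multiple of it is the effect of at most six switches with $\alpha\in[0,1)$.
After adding these switches, the switch items in every unmarked cell have total value $h\varepsilon$ modulo $1$.
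Each cell meets $O(K^4)$ switches and each switch meets $O(K)$ cells.
Since $\ell=K^6$, we can greedily give each new switch five standard ports so that no slot receives two items.

\step{Step 5: The unmarked cells.}
For each $x$, we partition the $y$ for which $(x,y)$ is unmarked into \textit{stars} of size $2K$ or $2K+1$ on which the layout is constant.
For service cells we use the sets $S_1$ and $S_2$.
For plain cells we treat the points $x$ in turn, and apply the Hajnal--Szemer\'edi theorem to the graph of pairs that are not plain or already lie in $K^3$ stars.
This is possible since that graph has maximum degree $O(v/K^2)$.

Fix $x$ and a star with layout $\iota$.
Split the star into halves $S$ and $S'$ of size $K$ or $K+1$.
Everything below is done for $(S,S')$ and again for $(S',S)$, and every fan has root $x$.
For $r\in\bbZ_{2\ell}$, define a \textit{link} of eight positions within a region:
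\begin{align*}
r=2s:&\quad(s,0),\ (s,1),\ (s,2),\dotsc,(s,7),\\
r=2s+1:&\quad(s,1),\ (s+1\bmod\ell,0),\ (s,8),\dotsc,(s,13).
\end{align*}
In order, they are its \textit{entry}, its \textit{exit}, its \textit{port}, four \textit{options} and a \textit{spare}.
The exit of each link is the entry of the next, and links are otherwise disjoint.
For $1\leq p\leq K+1$, the $p$th \textit{copy} of link $r$ is this link in region $p$ if $r$ is even, and in region $2K+p$ if $r$ is odd.
All copies are disjoint.
In a cell of $\set x\times S$, call a slot \textit{occupied} if it is the image under $\iota$ of one of the $12\ell$ nonspare positions of links in region $0$, or of a position in a $p$th copy with $p\leq\abs{S'}$.

First add a fan with leaves $S$ and zero offsets.
It puts an imaginary $\varepsilon$ in every unoccupied slot, and an imaginary $8\varepsilon$ in the spare of every $p$th copy with $p\leq\abs{S'}$.
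These total $(h-12\ell)\varepsilon\leq1$.
It divides the rest of its total value $4$ into equal real items in four standard ports that no switch uses on this star.
This is a valid profile, because each of the following is a disjoint union of $O(\log K)$ affine subspaces: $A\setminus\iota(\calT)$, an interval of regions, and an affine subspace with at most four points removed.

Now let $y$ be the $p$th point of $S$.
Let $a_r$ be the value, possibly $0$, of the item now in the port of link $r$ in region $0$ of $(x,y)$.
All switch items lie in these ports, so Step~4 gives $\sum_ra_r\equiv h\varepsilon-(h-12\ell)\varepsilon=12\ell\varepsilon\pmod1$.
Hence there are $b_r\in[0,1)$, indexed by $r\in\bbZ_{2\ell}$, for which
\begin{equation*}
n_r:=2+6\varepsilon+b_r-b_{r-1}-a_r
\end{equation*}
is always an integer.
Note $0\leq n_r\leq3$.
Define a profile on link $r$ as follows.
The entry gets an imaginary $\tau-b_{r-1}$, and the exit a real $b_r$.
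The port gets the complement of the item already there.
Of the options, $n_r$ get an imaginary $\varepsilon$ and the others get $\tau$.
The spare gets nothing.
The total is $6\tau+b_r-b_{r-1}-a_r-n_r=4$.
Add a fan with this profile and leaves $\set y\cup S'$, with offsets that place it in region $0$ for $y$ and in the $p$th copy for the leaves in $S'$.

To cancel its effect on $S'$, add a second fan with leaves $S'$ on the same copy.
It has the complementary items in the seven nonspare positions and a real $\tau-8\varepsilon$ in the spare.
Its total is $7\tau-4+\tau-8\varepsilon=4$, as required.

Every slot over the star now satisfies ($*$), except for the unoccupied reserved slots and the options in region $0$ that got $\varepsilon$.
Each of these lacks a real $1$.
Fix a coset of $A_0$, and let $n$ be the number of reserved slots in it.
Half of the regions are entirely unoccupied, and changing the region does not change the coset.
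So each cell has between $n/2$ and $n$ deficient slots in this coset.
List the deficient slots cell by cell, and deal them cyclically into $n$ piles.
Each pile has at least $K$ slots, all from different cells, and so is filled by a unit fan.
Now ($*$) holds in every slot.
Each star carries $O(K^7)$ fans, so each pair of points lies in $O(K^{10})$ leaf sets altogether.

\step{Step 6: Realization.}
An affine subspace of odd dimension is a union of two of even dimension, so we may assume that the subspaces $V_s$ in each profile have even dimension.
Convolution on $\bbF_2^{2e}$ by $2^{-e}(-1)^{u_1u_2+\dotsb+u_{2e-1}u_{2e}}$ is symmetric and orthogonal.
Composing with translations gives commuting real symmetric orthogonal matrices $\bfF_s$ on $\bbR^A$, where $\bfF_s(b,b')$ is $\pm\abs{V_s}^{-1/2}$ if $b+b'\in V_s$ and is $0$ otherwise.
For a profile of total value $4$ with value $\alpha_s$ on $V_s$, form~\eqref{eq.Clifford} with $a_s^2=\alpha_s\abs{V_s}/4$ and with $\bfGamma_s$ of the appropriate type.
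For a unit fan use one term with $a_1=1$.
For a switch use five terms on $\bbR^2\otimes\bbR^A$, of which only the first interchanges the two coordinates of $\bbR^2$.
After padding with zero terms, all the $\bfGamma_s$ are indexed by one field $G$ of characteristic $2$ with $4K\leq\abs G\leq K^{O(1)}$.

Let $P=X\times A\times A_0\times G$.
We say that the pair $((x,b,a,\gamma),(y,b',a',\gamma'))$ lies in slot $b+b'+aa'$ of $(x,y)$.
For each fan and each $a\in A_0$, embed its matrix by locating row $(b,\gamma)$ at $(x,b,a,\gamma)$ and giving column $(s,\gamma_0)$ the set
\begin{equation}
\label{eq.columns}
\set{(y,\ s+e_y+aa',\ a',\ \gamma'):\ y\text{ a leaf},\ a'\in A_0,\ \gamma'\in G}.
\end{equation}
Do the same for each switch, with its extra coordinate selecting the root and the leaf set.
Use single embeddings for unit fans and fourfold embeddings otherwise.
The overlaps (E2) then give each pair in $P\times P$ exactly the fan and switch items of its slot.

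To choose the cliques, give the points $y$ of each leaf set distinct labels $\theta_y\in G$ and also labels $\delta_y\in A_0$, separately for each summand of a fourfold embedding.
We require that for each pair $\set{y,y'}$, the sums $\delta_y+\delta_{y'}$ be nonzero and different for different labelings.
A greedy choice works, since at each stage only $O(K^{11})$ labels are excluded.
Partition~\eqref{eq.columns} into the cliques
\begin{equation*}
\set{(y,\ s+e_y+a(a''+\delta_y),\ a''+\delta_y,\ \gamma''+\theta_y\gamma_0):\ y\text{ a leaf}},
\qquad a''\in A_0,\ \gamma''\in G.
\end{equation*}
No pair lies in two of these cliques.
Indeed, the difference of its third coordinates determines the labeling, and the differences of its second and fourth coordinates then determine $a$ and $\gamma_0$.
Moreover, each such pair lies in a plain cell and in a slot from $A_0$, which is not reserved.
So the overlaps (E1) supply some of the background items, each just once.

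Consider the graph on $P$ of pairs that lie in a marked cell, a reserved slot, or one of these cliques.
A labeling that involves $y$ and $y'$ joins a point over $y$ to at most $\abs{A_0}\abs G$ points over $y'$.
So the graph has maximum degree $O(K^{-39}+K^7/h+K^{10}/h)\abs P\leq\abs P/K^{12}$.
By Lemma~\ref{lem.cliques}, the remaining pairs of distinct points split into cliques of size at least $K$, and we add an array on each.
For each background pair $(p,p)$, we add one vector common to all bases and located at $p$.
Call the resulting system $\Sigma$.
Let $\Sigma'$ be obtained from $\Sigma$ by replacing each embedding with arrays on its cliques.
The items of $\Sigma'$ are exactly the background items.

The system $\Sigma$ still has the unwanted overlaps (E3), and we use~\eqref{eq.half} to separate them from (E2).
For each $(\zeta,\xi)\in F\times F$, take a copy of $\Sigma$ if $\xi\in F_0$, and a copy of $\Sigma'$ otherwise.
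In basis $i$ of this copy, relocate the row vectors from $p$ to $(p,\zeta+\lambda_i(\xi+1))$, and all other vectors from $p$ to $(p,\zeta+\lambda_i\xi)$.
In the direct sum, $((p,z),(p',z'))$ receives the background item of $(p,p')$, if there is one, exactly once.
By~\eqref{eq.half}, it also receives the fan and switch items of exactly one of $(p,p')$ and $(p',p)$.
Since $t$, the types and the background are symmetric, ($*$) holds in either case.

Finally, we restore the devices of Step~1.
Identify $A\times A_0\times G\times F$ with a field, and choose distinct $\lambda_i'$ in it.
Take a copy of all the devices for each pair $(\zeta,\xi)$ of field elements, relocating the vectors of basis $i$ from $x$ to $(x,\zeta+\lambda_i'\xi)$.
Each pair of locations over a cell then receives the device items of that cell once.
The number of untagged vectors of each basis at each location is a multiple of $K/2$.
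The theorem follows with $Z=F\times A\times A_0\times G\times F\times\set{1,2,3,4}$.
\end{proof}

\section{New mutually unbiased bases}

Applying real Hadamard matrices at the locations of Theorem~\ref{thm.completion} can only give dimensions divisible by $g$.
To reach every $d$, we add a small number of exceptional vectors to each basis, and use the marked cells to absorb the disturbance they cause.
The exceptional vectors are built from unimodular vectors with prescribed correlations, which the next two lemmas provide.

\begin{lemma}
\label{lem.sums}
Let $p_1,\dotsc,p_L\in\bbC$ have modulus at most $B$, where $B\geq1$.
If $n\geq(2L+1)\lceil2B(1+\log L)\rceil$, then there are real $\vartheta_1,\dotsc,\vartheta_n$ with $\sum_s\rme^{\rmi l\vartheta_s}=p_l$ for $1\leq l\leq L$.
\end{lemma}

\begin{proof}
Split $n$ into $\lceil2B(1+\log L)\rceil$ parts of size at least $2L+1$, and share each $p_l$ equally among them.
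This reduces us to the case where $\sum_l\abs{p_l}/l\leq\frac12$ and $n\geq2L+1$.
Let $f$ be the Taylor polynomial of degree $L$ of $\exp(-\sum_lp_lz^l/l)$.
On the closed unit disk $\abs{f-1}\leq\rme^{1/2}-1<1$, so $f$ has no zeros there.
Let $\tilde f(z)=z^n\overline{f(1/\bar z)}$.
Then $\tilde f/f$ vanishes at $0$ and has modulus $1$ on the unit circle, so $f+\tilde f$ has no zeros inside the circle.
Its zeros are invariant under $z\mapsto1/\bar z$, so $f+\tilde f=\prod_{s=1}^n(1-\rme^{\rmi\vartheta_s}z)$.
Since $z^{L+1}$ divides $\tilde f$, comparing logarithms gives the result.
\end{proof}

\begin{lemma}
\label{lem.seventeen}
For $0<\alpha\leq10^{-3}$, there are nonzero even real functions $\bff_1,\bff_2,\bff_3$ on $\set{-8,\dotsc,8}$, orthogonal to each other and to $\bfone$, such that
\begin{equation}
\label{eq.four layers}
\abs{\alpha+s\bff_1(u)+\rmi s'\bff_2(u)+\rmi ss'\bff_3(u)}=1
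\end{equation}
for all $u$ and all $s,s'\in\set{\pm1}$.
In particular, $\alpha^2+\bff_1(u)^2+\bff_2(u)^2+\bff_3(u)^2=1$.
\end{lemma}

\begin{proof}
We give each $u$ a triple $(x,y,y')$ with $(\alpha+x)^2+y^2=(\alpha-x)^2+y'^2=1$, and let $(\bff_1,\bff_2,\bff_3)=(x,\frac12(y+y'),\frac12(y-y'))$.
This ensures~\eqref{eq.four layers}.
Since $y^2-y'^2=-4\alpha x$, orthogonality holds provided that each of $x$, $y$, $y'$, $xy$ and $xy'$ sums to zero.

Let $b=(1-\alpha^2)^{1/2}$.
For $y_1+y_2=b/4$, let $x_1=(1-y_1^2)^{1/2}-\alpha$ and $x_2=-(1-y_2^2)^{1/2}-\alpha$.
The quantity $x_1y_1+x_2y_2$ is negative at $y_1=b/12$ and positive at $y_1=b/6$, so it vanishes in between.
At such a point $\abs{\alpha-x_e}\leq1$ for $e=1,2$, because $2\alpha<y_2^2/2$.
Let $y_e'=(1-(\alpha-x_e)^2)^{1/2}$.
Give $u=0$ the triple $(0,-b,-b)$, and give the eight pairs $\pm u$ the eight triples $(x_e,y_e,\pm y_e')$ and $(-x_e,\pm y_e',y_e)$.
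All five sums vanish.
\end{proof}

\begin{theorem}
\label{thm.main}
There is an absolute constant $c>0$ such that $N(d)\geq d^c$ for all $d\geq2$.
\end{theorem}

\begin{proof}
Let $K$ be a power of $2$ with $d^{c_0}\leq K<2d^{c_0}$.
We construct $k=\lfloor K^{1/18}\rfloor$ MUBs for every large $d$.
Since $N(d)\geq3$ always, decreasing $c$ then covers the remaining $d$.
Finitely many quantities below are bounded by $K^{O(1)}$ with absolute implied constants, and we fix $c_0>0$ so small that they are all at most $d^{1/100000}$.
Take $g$ from Theorem~\ref{thm.completion} with $C=1/c_0$, and let $\kappa=g^2$ and $\theta=d^{-1/1000}$.

\step{Step 1: Parameters.}
We claim there are positive integers $n,w,\rho$ such that, with $m=4gn^4$, $M=gm$ and $v=\kappa w$,
\begin{equation}
\label{eq.parameters}
d=vM+\rho,\qquad 17\mid\rho,\qquad\theta\leq\frac{\rho}{\kappa M}\leq2\theta,\qquad1\leq\tau:=\frac{16m^2}{d}\leq1+K^{-24}.
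\end{equation}
The last condition holds for $n_0\leq n\leq(1+K^{-25})n_0$, where $n_0=(d/(256g^2))^{1/8}$.
In this range take $n=1+17n'$, and consider $d/(17\kappa M)=d/(68g^4n^4)$ as a function of $n'$.
Its $q$th multiple has a fifth derivative of order $q/(g^2n_0)$.
By van der Corput's estimate and the Erd\H{o}s--Tur\'an inequality with $R=n_0^{1/31}$, its values have discrepancy at most $K^{O(1)}n_0^{-1/31}<\theta/17$.
Choose $w_0\in\set{0,\dotsc,16}$ with $4g^4w_0\equiv d\pmod{17}$.
For some $n$, the fractional part of $d/(17\kappa M)$ lies between $(w_0+\theta)/17$ and $(w_0+2\theta)/17$.
Then $w=\lfloor d/(\kappa M)\rfloor$ is congruent to $w_0$ modulo $17$, and~\eqref{eq.parameters} follows.

Let $\nu=\kappa M/d$ and $\sigma=\rho/\sqrt d$, so that $1/\nu=w+\rho/(\kappa M)$.
Up to factors $K^{O(1)}$, the numbers $v$, $w$ and $M$ have size $\sqrt d$, and $\rho$ has size $\theta\sqrt d$.
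In particular $\sigma\rightarrow0$.
Take $\bff_1,\bff_2,\bff_3$ from Lemma~\ref{lem.seventeen} with
\begin{equation*}
\alpha^2=\frac{(1-\sigma)\sqrt d}{\kappa^3M}\leq\frac4{g\kappa^3}.
\end{equation*}

\step{Step 2: A frame for $\bbC^\rho$.}
Let $\rho'=\rho/17$, and index $\bbC^\rho=\bbC^{17}\otimes\bbC^{\rho'}$ by $\set{-8,\dotsc,8}\times\set{\frac{1-\rho'}2,\dotsc,\frac{\rho'-1}2}$.
The vectors with $\bff(-u)=\overline{\bff(u)}$ form a real space $\calR$ of dimension $\rho$ on which the inner product is real.
It contains every complex exponential, including the tensor products of the unimodular Fourier bases of the two factors.

Choose integers $a$ and $\ell_1$ with $a\rho'+\ell_1=\lfloor1/(17\nu)\rfloor$ and $0\leq\ell_1-\rho\log^2d\leq\rho'$.
Let
\begin{equation*}
\beta=a\rho'+\ell_1-\frac1{17\nu}\in(-1,0],
\qquad
\ell_2=w-\kappa^2-a(\rho-17)-17\ell_1.
\end{equation*}
Then $a$ has size $1/\theta$ up to a factor $K^{O(1)}$, and $\ell_2=17(a-\beta)-\kappa^2-\rho/(\kappa M)$.

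Let $X$ be a set of $v$ points.
Identify a subset $\Omega$ with $\bbZ_\kappa^3$, and partition the rest into $w-\kappa^2$ sets of size $\kappa$.
These sets and the $3\kappa^2$ axis-parallel lines of $\Omega$ are the \textit{clusters}.
We give each cluster $Y$ a vector $\bff_Y\in\calR$.
\begin{itemize}
\item
The lines of $\Omega$ in direction $e=1,2,3$ get $\bff_e\otimes\bfone$.
\item
Each of the $\rho-17$ products of Fourier vectors whose second factor is nonconstant is given to $a$ \textit{main} clusters.
\item
By Lemma~\ref{lem.sums}, some $\ell_1$ exponentials in $\bbC^{\rho'}$ have frame operator $(\ell_1-\beta)\bfI+\beta\bfJ$.
Their products with the Fourier vectors of $\bbC^{17}$ are given to $17\ell_1$ \textit{auxiliary} clusters.
\item
The last $\ell_2$ clusters, also called auxiliary, get vectors $\bff\otimes\bfone$, where the $\bff$ are unimodular and have frame operator
\begin{equation*}
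\bfB=17(a-\beta)\bfI-\kappa^2\sum_{e=1}^3\bff_e^{}\bff_e^*-\frac1{\nu\sqrt d}\bfJ.
\end{equation*}
\end{itemize}
To see that this last choice is possible, note that $\kappa^2\alpha^2=(1-\sigma)/(\nu\sqrt d)$ and $\sigma/(\nu\sqrt d)=\rho/(\kappa M)$.
By Lemma~\ref{lem.seventeen}, every diagonal entry of $\bfB$ is therefore $\ell_2$.
The other entries are $O(\kappa^2)$, and $\bfB$ is real and symmetric with $\bfB(u,u')=\bfB(-u',-u)$.
Let $s_u=\operatorname{sgn}(u)5^{\abs u}$.
For $u>u'$, the only coincidences among the differences $s_u-s_{u'}$ are those between $(u,u')$ and $(-u',-u)$.
So Lemma~\ref{lem.sums} provides suitable vectors of the form $\bff(u)=\rme^{\rmi s_u\vartheta}$.

Every $\bff_Y$ with $Y\not\subseteq\Omega$ is unimodular.
The main clusters and the first $17\ell_1$ auxiliary clusters together have frame operator $\nu^{-1}\bfI-17(a-\beta)\bfI\otimes\bfJ$.
Adding the others gives
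\begin{equation}
\label{eq.frame}
\nu\sum_Y\bff_Y^{}\bff_Y^*+\frac1{\sqrt d}\bfJ=\bfI.
\end{equation}

\step{Step 3: The exceptional vectors.}
Let $W\subseteq\bbR^\Omega$ be the $\kappa$-dimensional space of functions of the coordinate sum, and let $\bfz=\kappa^{-3/2}\bfone\in W$.
Take an array on $Y\cup\set\infty$ for each cluster $Y$, and form the orthogonal sum of the complex spans of $W$ and of all these tuples.
As in Definition~\ref{def.embedding}, basis $i$ will contain each tuple with $T_i\neq\infty$, located at $T_i$.

Apply a normalized Sylvester Hadamard matrix to the $\kappa$ tuples from $Y$ with $T_i=\infty$.
This gives vectors $\bfe_{Y,1},\dotsc,\bfe_{Y,\kappa}$, where $\bfe_{Y,1}$ is their normalized sum.
If $Y$ is a line in direction $2$ or $3$, multiply $\bfe_{Y,1}$ by $\rmi$.
The rest of basis $i$ is built from $W$ and these vectors, with coefficients that do not depend on $i$.
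It begins with the $\rho$ \textit{exceptional vectors}
\begin{equation*}
\bfpsi_{u}=d^{-1/4}\bfz+\sqrt\nu\sum_Y\bff_Y(u)\bfe_{Y,1}.
\end{equation*}
They are orthonormal by~\eqref{eq.frame}.
Exceptional vectors from different bases have inner product $d^{-1/2}$.

We now complete the basis sparsely.
Take an orthonormal basis of $\calR$ that contains multiples of $\bfone$, of each $\bff_e\otimes\bfone$, and of each main vector.
For each member $\bfphi$, write $\sum_u\overline{\bfphi(u)}\bfpsi_u=\bft_{\bfphi}+\bft_{\bfphi}'$, where $\bft_{\bfphi}'$ is the part on the auxiliary clusters.
All coefficients here are real.
The vector $\bft_{\bfphi}$ is $\sqrt\sigma\,\bfz$ when $\bfphi$ is the normalization of $\bfone$.
Otherwise it is a multiple of the sum, possibly empty, of those $\bfe_{Y,1}$ for which $Y$ is not auxiliary and $\bff_Y$ is parallel to $\bfphi$.
So the $\bft_{\bfphi}$ have disjoint supports, and hence the $\bft_{\bfphi}'$ are mutually orthogonal.
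The exceptional vectors therefore extend to an orthonormal basis of the span of $\bfz$ and all the $\bfe_{Y,s}$ by the following real combinations, which we call \textit{rows}:
\begin{itemize}
\item for each $\bfphi$, an orthonormal basis of the zero-sum combinations of the $\bfe_{Y,1}$ occurring in $\bft_{\bfphi}$;
\item for each $\bfphi$ with $\bft_{\bfphi}$ and $\bft_{\bfphi}'$ both nonzero, a unit vector in their span that is orthogonal to their sum;
\item an orthonormal basis of the combinations of auxiliary $\bfe_{Y,1}$ that are orthogonal to every $\bft_{\bfphi}'$;
\item all $\bfe_{Y,s}$ with $s\geq2$.
\end{itemize}
Exactly one row $\bfr$ involves $\bfz$, and we may take $\ip{\bfr}{\bfz}=\sqrt{1-\sigma}$.

Divide the $\rho-17$ main vectors into three nearly equal classes, and let $X_0,X_1,X_2$ be the unions of their clusters.
Each has at least $v/4$ points.
Let $\iota$ be an isometry from $\bfz^\perp\subseteq\bbR^\Omega$ onto the real span of $\kappa^3-1$ rows $\bfe_{Y,2}$ from distinct clusters in $X_0$.
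Define an isometry $\Lambda$ on $\bbR^\Omega$ by
\begin{equation*}
\Lambda\bfz=\bfr,
\qquad
\Lambda\bfw=\sqrt{1-\sigma}\,\bfw+\sqrt\sigma\,\iota\bfw\quad(\bfw\in W\cap\bfz^\perp),
\qquad
\Lambda\bfw=\iota\bfw\quad(\bfw\perp W).
\end{equation*}
Replace $\bfr$ and those $\kappa^3-1$ rows by the following \textit{special rows}:
$\Lambda\bfdelta_x$ for $x\in\Omega$, and $\sqrt\sigma\,\bfw-\sqrt{1-\sigma}\,\iota\bfw$ for $\bfw$ in an orthonormal basis of $W\cap\bfz^\perp$.
Basis $i$ is now complete.
Only special rows have components in $W$, and only the $\Lambda\bfdelta_x$ involve $\bfz$.
If $x\neq y$ lie on a common line, then their coordinate sums differ, so the $W$-components of $\Lambda\bfdelta_x$ and $\Lambda\bfdelta_y$ are orthogonal.

\step{Step 4: Locating the rows.}
Each row involves at most one $\bfe_{Y,s}$ per cluster, and the clusters it involves are disjoint.
Call their union its \textit{shadow}.
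A shadow meets at most one $X_b$.
The row has \textit{class} $b$ if its shadow meets $X_b$, and class $0$ if it meets none of them.

At most $K^{O(1)}\rho\log^2d$ points lie outside the main clusters, and the same bound holds for the number of rows whose shadows contain such a point.
Each row involves at most $K^{O(1)}/\theta$ main clusters, and each main cluster is involved in at most $K^{O(1)}/\theta$ rows.
So every shadow has at most $\sqrt\theta\,v$ points and meets at most $\sqrt\theta\,v$ shadows.

We group the rows into \textit{bundles} having one class and disjoint shadows.
Bundle each special row with $\kappa-1$ rows $\bfe_{Y,2}$ from further distinct clusters in $X_0$.
Each class then has $R$ rows left, where $v/5\leq R\leq2v$.
The Hajnal--Szemer\'edi theorem with $\lceil R/\kappa\rceil$ colors splits them into bundles of size $\kappa$ or $\kappa-1$, with fewer than $\kappa$ of the latter.
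Locate the bundle containing $\Lambda\bfdelta_x$ at $x$.
Locate the other bundles of class $b$ at distinct points of $X_{b+1\bmod3}$, using distinct clusters for those that contain special rows.
Wherever a bundle of size $\kappa-1$ is located, enlarge the space by one unit vector that is located there and belongs to all $k$ bases.

Call all these located vectors \textit{border vectors}.
The number $n_x$ of them in each basis at $x$ is a multiple of $\kappa$, and $n_x\leq4\kappa$.
Their overlaps occur in four ways:
\begin{itemize}
\item between distinct points of a cluster;
\item between the location of a row and its shadow, in either order;
\item between locations of special rows, though never between distinct points of a line;
\item on the diagonal, at the added vectors.
\end{itemize}
No cell arises twice.
For the second kind, note that rows located in $X_{b+1}$ have shadows disjoint from $X_{b+1}\cup X_{b+2}$, that rows whose shadows meet $\Omega$ are located in $X_1$, and that shadows in a bundle with a special row avoid $\Omega\cup X_1\cup X_2$.
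Thus each cell $(x,y)$ has at most one overlap.
It is real or imaginary, and neither its type nor its squared modulus $\phi(x,y)\leq1$ depends on $i$ and $j$ or on the order of $x$ and $y$.
Mark the cells with $\phi>0$.
There are $O(\kappa\sqrt\theta\,v)\leq v/K^{50}$ of them in each row, and $O(\kappa^3)\leq\sqrt v$ on the diagonal.

Next consider the inner products of the border vectors of basis $j$ at $y$ with the vector $\bfpsi_u$ of basis $i$.
If $y\notin\Omega$ lies in the cluster $Y$, the only nonzero one comes from the tuple with $T_i=\infty$ and $T_j=y$, and it equals $(M/d)^{1/2}\bff_Y(u)$.
If $y\in\Omega$, they come from $\Lambda\bfdelta_y$ and three such tuples, and they equal
\begin{equation}
\label{eq.Omega}
(M/d)^{1/2}\bigl(\alpha,\ \bff_1(u_1),\ \rmi\bff_2(u_1),\ \rmi\bff_3(u_1)\bigr),
\end{equation}
where $u_1$ is the first coordinate of $u$.
In both cases the squared moduli sum to $M/d$.
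Parseval's identity now gives
\begin{equation}
\label{eq.mass}
\sum_{y\in X}\phi(x,y)=n_x-\frac{\rho M}d.
\end{equation}

\step{Step 5: Applying the Hadamard matrices.}
Let $t=\tau-16\phi/g^2$, and give each marked cell the type opposite to that of its border overlap.
By~\eqref{eq.parameters} and~\eqref{eq.mass},
\begin{equation*}
\sum_{y\in X}t(x,y)=\frac{16}{g^2}\Bigl(\frac{vM^2}d-n_x+\frac{\rho M}d\Bigr)=\frac{16(M-n_x)}{g^2}.
\end{equation*}
This is an integer, since $\kappa=g^2$ divides $M$ and $n_x$.
So Theorem~\ref{thm.completion} applies, and we take the direct sum of its system with the bases above.
Averaging over signs shows that the squared moduli of its overlaps at $((x,z),(y,z'))$ sum to $t(x,y)/16$.
By Parseval's identity, each of its bases has $g\sum_yt(x,y)/16=m-n_x/g$ vectors at each $(x,z)$.

Fix a basis and a point $x$.
Take a real Hadamard matrix of order $m$, and identify $Z$ with an elementary abelian $2$-group.
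To the vectors at $(x,z)$, assign the vectors $m^{-1/2}\bfdelta_z\otimes\bfh$, where $\bfh$ runs through the first $m-n_x/g$ rows of this matrix.
To the $n_x$ border vectors at $x$, assign the vectors $M^{-1/2}\chi\otimes\bfh$, where $\chi$ is a character of $Z$ and $\bfh$ is one of the last $n_x/g$ rows.
The assigned vectors form an orthonormal basis of $\bbR^M$.

When $x\in\Omega$ we make this assignment with more care.
For one fixed $\bfh$, assign $M^{-1/2}\bfone\otimes\bfh$ to $\Lambda\bfdelta_x$.
For each of the $k-1$ other bases, give the three corresponding tuples in~\eqref{eq.Omega} the same $\bfh$ and characters of the form $\chi$, $\chi'$ and $\chi\chi'$.
Since $g\geq K$, disjoint triples of nontrivial characters of this form can be chosen greedily.

Replace the $M$ basis vectors $\bfphi_b$ over $x$ by the $M$ vectors $\sum_b\bfw_b(s)\bfphi_b$, where $\bfw_b$ is the vector assigned to $\bfphi_b$ and $s\in Z\times\set{1,\dotsc,m}$.
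Keep the exceptional vectors.
We obtain $k$ orthonormal bases with $vM+\rho=d$ vectors each, so the space has dimension $d$.

It remains to check~\eqref{eq.MUB}, which we already know for two exceptional vectors.
The inner product of a new vector with an exceptional vector is $\pm d^{-1/2}$ times either a unimodular number $\bff_Y(u)$ or, by~\eqref{eq.Omega} and our choice of characters, the unimodular number in~\eqref{eq.four layers}.
The inner product of two new vectors over $x$ and $y$ is $S/m\pm S'/M$.
Here $S$ is a signed sum of the overlaps at some $((x,z),(y,z'))$, and $S'$ is the border overlap at $(x,y)$, or $0$ if there is none.
When $S'\neq0$, one of $S$ and $S'$ is real and the other is imaginary.
So the squared modulus is always
\begin{equation*}
\frac{t(x,y)}{16m^2}+\frac{\phi(x,y)}{M^2}=\frac{\tau}{16m^2}=\frac1d.\qedhere
\end{equation*}
\end{proof}

We close with some remarks.
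Complex scalars cannot be avoided in Theorem~\ref{thm.main}: two real unbiased bases give a real Hadamard matrix, and so require $d\leq2$ or $4\mid d$.
Also, Theorem~\ref{thm.main} determines the order of $\log N(d)$ but not its leading constant.
Our exponent is far smaller than that of~\cite{WocjanB05} for square dimensions, mainly because $g$ is a large power of $K$.

\begin{problem}
Determine $\liminf_{d\rightarrow\infty}\log N(d)/\log d$, which by Theorem~\ref{thm.main} lies in $(0,1]$.
In particular, is it at least $\frac12$?
\end{problem}

Finally, the construction yields a fourth basis only in enormous dimensions, whereas three is the maximum in dimension $6$~\cite{OpenAI26}.

\begin{problem}
What is the smallest $d\equiv2\bmod4$ with $N(d)\geq4$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{BoseSP60}
R.~C.~Bose, S.~S.~Shrikhande, E.~T.~Parker,
Further results on the construction of mutually orthogonal Latin squares and the falsity of Euler's conjecture,
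Canad.\ J.\ Math.\ 12 (1960) 189--203.

\bibitem{CardenesT26}
M.~C\'ardenes Wuttig, J.~Tindall,
More mutually unbiased bases,
arXiv:2609.40311 (2026).

\bibitem{CasazzaFMWZ11}
P.~G.~Casazza, M.~Fickus, D.~G.~Mixon, Y.~Wang, Z.~Zhou,
Constructing tight fusion frames,
Appl.\ Comput.\ Harmon.\ Anal.\ 30 (2011) 175--187.

\bibitem{ChowlaES60}
S.~Chowla, P.~Erd\H{o}s, E.~G.~Straus,
On the maximal number of pairwise orthogonal Latin squares of a given order,
Canad.\ J.\ Math.\ 12 (1960) 204--208.

\bibitem{FickusJMP18}
M.~Fickus, J.~Jasper, D.~G.~Mixon, J.~Peterson,
Tremain equiangular tight frames,
J.\ Combin.\ Theory Ser.~A 153 (2018) 54--66.

\bibitem{FickusMJ16}
M.~Fickus, D.~G.~Mixon, J.~Jasper,
Equiangular tight frames from hyperovals,
IEEE Trans.\ Inform.\ Theory 62 (2016) 5225--5236.

\bibitem{FickusMT12}
M.~Fickus, D.~G.~Mixon, J.~C.~Tremain,
Steiner equiangular tight frames,
Linear Algebra Appl.\ 436 (2012) 1014--1027.

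\bibitem{GeramitaS79}
A.~V.~Geramita, J.~Seberry,
Orthogonal designs: Quadratic forms and Hadamard matrices,
Marcel Dekker, 1979.

\bibitem{HajnalS70}
A.~Hajnal, E.~Szemer\'edi,
Proof of a conjecture of P.~Erd\H{o}s,
in: Combinatorial Theory and Its Applications II, North-Holland (1970) 601--623.

\bibitem{Ivanovic81}
I.~D.~Ivanovi\'c,
Geometrical description of quantal state determination,
J.\ Phys.~A 14 (1981) 3241--3245.

\bibitem{KlappeneckerR04}
A.~Klappenecker, M.~R\"otteler,
Constructions of mutually unbiased bases,
Lecture Notes in Comput.\ Sci.\ 2948 (2004) 137--144, arXiv:quant-ph/0309120.

\bibitem{KuipersN74}
L.~Kuipers, H.~Niederreiter,
Uniform distribution of sequences,
Wiley, 1974.

\bibitem{McNultyW26}
D.~McNulty, S.~Weigert,
Mutually unbiased bases in composite dimensions -- a review,
Quantum 10 (2026) 2051.

\bibitem{MuzychukX06}
M.~Muzychuk, Q.~Xiang,
Symmetric Bush-type Hadamard matrices of order $4m^4$ exist for all odd $m$,
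Proc.\ Amer.\ Math.\ Soc.\ 134 (2006) 2197--2204.

\bibitem{OpenAI26}
OpenAI,
The maximum number of mutually unbiased bases in dimension six,
preprint, github.com/openai/math (2026).

\bibitem{Titchmarsh86}
E.~C.~Titchmarsh,
The theory of the Riemann zeta-function, 2nd ed.,
Oxford University Press, 1986.

\bibitem{Wilson74}
R.~M.~Wilson,
Concerning the number of mutually orthogonal Latin squares,
Discrete Math.\ 9 (1974) 181--198.

\bibitem{WocjanB05}
P.~Wocjan, T.~Beth,
New construction of mutually unbiased bases in square dimensions,
Quantum Inf.\ Comput.\ 5 (2005) 93--101.

\bibitem{WoottersF89}
W.~K.~Wootters, B.~D.~Fields,
Optimal state-determination by mutually unbiased measurements,
Ann.\ Physics 191 (1989) 363--381.

\end{thebibliography}
\end{document}
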